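\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}[cor]{Lemma}
\newtheorem{prop}[cor]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\hh}{\mathbf h}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title[Non-uniqueness in dimension four]{Four-dimensional Ricci solitons and non-uniqueness of Ricci flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in dimension four, a shrinking Ricci soliton and two topologically distinct expanding Ricci solitons, all smooth, complete and asymptotic to the same cone. As a consequence, there are Ricci flows on closed four-manifolds which can be continued smoothly past their first singular time on arbitrarily many non-homeomorphic manifolds. Since Ricci flow through singularities is unique in dimension three, four is the lowest dimension in which uniqueness fails.
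\end{abstract}

\maketitle

\section{Introduction}
A \emph{Ricci soliton with expansion constant} $\lambda$ is a Riemannian manifold $(M,g)$ together with a vector field $X$ for which
\begin{equation}\label{sol}
\mathcal S(g,X):=\Ric(g)+\tfrac12L_Xg-\lambda g=0.
\end{equation}
It is \emph{shrinking} if $\lambda>0$, \emph{expanding} if $\lambda<0$, and \emph{gradient} if $X=\nabla f$. Scale so that $\lambda=\pm\frac12$ and let $\psi_t$ be the flow of $X$ for time $-\frac1{2\lambda}\log|t|$. Then
$$g_t=|t|\,\psi_t^*g$$
is a Ricci flow, defined for $t<0$ in the shrinking case and for $t>0$ in the expanding case. Let $C$ be a cone with metric $g_C=\d r^2+r^2\gamma$ and smooth closed link. We say that the soliton is \emph{asymptotic to} $C$ if the complement of a compact set can be identified with $\{r>R\}\subset C$ so that $X=\lambda r\p_r$ and $g_t$ extends smoothly to $t=0$ with value $g_C$. A shrinker and an expander with the same cone fit together into a Ricci flow which passes through a singularity. It is a basic question whether the past of such a flow determines its future.

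In dimension two, gradient solitons are classified, see Bernstein and Mettler \cite{BM}. There the only shrinker with a conical end is the flat plane, and each cone angle is realized by exactly one gradient expander on $\R^2$. In dimension three, Kleiner and Lott \cite{KL} constructed flows through singularities and Bamler and Kleiner \cite{BK} proved that they are unique. On the other hand, Angenent and Knopf \cite{AK} found shrinkers in dimensions five to nine whose cones have many expanders.

Dimension four has remained open. Feldman, Ilmanen and Knopf \cite{FIK} found a K\"ahler flow through a conical singularity, but a K\"ahler cone has at most one K\"ahler expander \cite{CDS}. More recent work on flows out of a given cone includes the degree theory of Bamler and Chen \cite{BC}, the non-K\"ahler expander of \cite{BCC} and the non-self-similar flows of \cite{DOS}. For the uniqueness question, however, the cone must itself be produced by a smooth flow. By a gluing construction we obtain such cones. Let $\Gamma_n=\langle e^{\pi i/n},j\rangle\subset\HH$ be the binary dihedral group of order $4n$, acting by left multiplication.

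\begin{thm}\label{T1}
For all sufficiently large $n$ there is a cone $C_n$, with link diffeomorphic to $\mathbb S^3/\Gamma_n$, to which each of the following smooth, complete, connected four-dimensional Ricci solitons is asymptotic:
\begin{enumerate}
\item a gradient shrinking soliton with Euler characteristic $n+1$;
\item two expanding solitons:
\begin{enumerate}
\item one with Euler characteristic $n+1$;
\item one on a plane bundle over $\R\mathbb P^2$, with Euler characteristic $1$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{rem}
Both expanders are manifolds, so the ambiguity does not come from the choice of whether to resolve an orbifold point. We do not need, and do not claim, that the expanders are gradient.
\end{rem}

The same phenomenon occurs on closed manifolds. Let $Z$ be a compact length space which is a smooth Riemannian manifold $(Z_{\rm reg},g_Z)$ away from finitely many points. We say that $(M,g_t)$ \emph{converges to} $Z$ if it does so in the Gromov--Hausdorff sense and $e^*g_t\to g_Z$ locally smoothly for some open embedding $e:Z_{\rm reg}\to M$.

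\begin{thm}\label{T2}
Let $n$ be as in Theorem \ref{T1} and let $k\geq1$. There are a space $Z$ with $2k$ conical points modeled on $C_n$, closed connected four-manifolds $M,M_0,\dots,M_{2k}$, and $\delta>0$ so that:
\begin{enumerate}
\item $M$ carries a smooth Ricci flow for $-\delta\leq t<0$, which becomes singular and converges to $Z$ as $t\nearrow0$;
\item each $M_i$ carries a smooth Ricci flow for $0<t\leq\delta$, which converges to $Z$ as $t\searrow0$;
\item all of these flows satisfy $|\Rm|\leq C/|t|$;
\item $\chi(M_i)=\chi(M)-in$.
\end{enumerate}
\end{thm}

\begin{cor}
In dimension four, the initial metric does not determine the homotopy type of a closed Ricci flow after a singularity. This holds even among flows which are smooth except at one time, at which they have finitely many conical points.
\end{cor}

\begin{rem}
We make no assertion about generic initial metrics.
\end{rem}

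The heuristic picture is as follows. The centers of a Gibbons--Hawking metric \cite{GH} behave like particles which exert no force on each other. The soliton term pushes them outward if $\lambda>0$ and inward if $\lambda<0$. We put many of them on a circle and hold them in place by a small Ricci-flat bubble at its center. A Schwarzschild bubble attracts and gives the shrinker. An oppositely oriented Atiyah--Hitchin bubble repels and gives the first expander. The second expander is a deformation of a quotient of one from \cite{FIK}.

Several ingredients come from earlier work. The use of the Atiyah--Hitchin manifold as a particle of negative mass is due to Sen \cite{Sen} and was made rigorous in \cite{Fos,SS}; there the orientations agree and no force arises. The interaction of oppositely oriented instantons, and its link with Ricci flow, is the subject of Brendle and Kapouleas \cite{BrK}. Our obstruction is of the kind found by Biquard \cite{Biq}, see also \cite{DO}. Attraction is balanced against a cosmological constant in \cite{DGSW}, and collapsed arrays of bubbles appear in the Einstein metrics of \cite{Oz}. The passage to closed manifolds follows ideas of Stolarski \cite{Sto} and of Gianniotis and Schulze \cite{GS}.

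Section \ref{S2} contains the linear theory, Section \ref{S3} the proof of Theorem \ref{T1}, and Section \ref{S4} the proof of Theorem \ref{T2}.

\section{Properties of the Ricci-flat models}\label{S2}
Put $N=2n$ and $\e=1/N$. In Sections \ref{S2} and \ref{S3} all constants are independent of $n$, and
$$A\lesssim B\quad\text{means}\quad A\leq C(\log N)^CB.$$
By a tensor we mean a symmetric two-tensor. We write
$$\J h=\Delta h+2\Rm(h),\qquad \beta h=\Div h-\tfrac12\d\tr h.$$
The linearization of $-2\Ric$ is $\Delta_Lh-L_{\beta h}g$, and the Lichnerowicz Laplacian $\Delta_L$ equals $\J$ if $g$ is Ricci-flat. Given a length scale $\rho$, we denote by $|h|_{j,\alpha}$ the local scale-invariant H\"older norm $|h|+\rho|\nabla h|+\cdots$. It is computed on the universal cover of a ball of radius $c\rho$, with $\alpha=\frac12$.

\subsection{The Gibbons--Hawking metrics}
Let the \emph{ring} be a set of $N-2$ equally spaced points on the horizontal unit circle in $\R^3$, each of weight $m_p=\e$. We use two configurations $P$ of total weight one:
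\begin{itemize}
\item[(S)] the ring and two \emph{poles} $(0,0,\pm z)$ of weight $\e$, where $\frac12\leq z\leq2$;
\item[(E)] the ring and the origin, which has weight $2\e$.
\end{itemize}
Set
$$V_p=\frac{m_p}{2|x-p|},\qquad V=\sum_{p\in P}V_p,\qquad \phi=\sum_{p\in P}m_p|x-p|,\qquad g_0=V^{-1}\theta^2+V\d x^2.$$
Here $\theta$ is a connection form with $\d\theta=*\d V$ on a circle bundle over $\R^3\setminus P$, and its period along the fibers is $2\pi\e$. Adding a point over each $p\in P$ gives a complete hyperk\"ahler space \cite{GH}. It is smooth, except for a $\mathbb Z_2$ orbifold point over the origin in case (E). We divide its volume form by $2\pi\e$, so that functions of $x$ are integrated against $V\d x$. The Euclidean gradient and Laplacian are denoted by $\p$ and $\Delta_x$. Thus $\Delta=V^{-1}\Delta_x$ on functions of $x$, and $\Delta\phi=4$.

Let $\mathsf D\subset SO(3)$ be the dihedral group of the ring. It contains a Klein four-group and fixes no vector. Each element of $\mathsf D\times\{\pm1\}\subset O(3)$ has a circle of lifts which multiply $\theta$ by its determinant. These lifts form a compact group $G$ of isometries. Fix a lift $\iota$ of $x\mapsto-x$. It is an involution, because the bundle has even degree over spheres about the origin. We will choose a closed subgroup $G'\subset G$ which maps onto $\mathsf D\times\{\pm1\}$, with $G'=G$ in case (S). We call $G'$-invariant tensors \emph{admissible}. The circle average of an admissible tensor is $G$-invariant.

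Let $d(x)$ be the distance from $x$ to $P$, let $p$ be a nearest point, and put
$$D=\e+d,\qquad \rho=V^{1/2}d+\e(V-V_p)^{-1/2}.$$
We have $|\p^jV|\leq C_jVd^{-j}$. At a point of $P$, the metrics $\rho(p)^{-2}g_0$ converge as $n\to\infty$ to the Taub--NUT metric or its $\mathbb Z_2$ quotient. So local covers of $g_0$ have uniformly bounded geometry at scale $\rho$. On bounded subsets of $\R^3$,
\begin{equation}\label{basic}
D\lesssim\rho\lesssim D,\qquad D/d\lesssim V\lesssim D/d,\qquad |\p V^{-1}|\lesssim D^{-1},\qquad|\p^2\phi|\leq CV.
\end{equation}
For $\e\leq s\leq t$, the set $\{D\leq s\}$ meets a ball of radius $t$ in volume at most $Cs^2t$. Dyadic summation therefore gives, for integrals over a bounded set,
\begin{equation}\label{pot}
\int\frac{D^{-2}(D/d)^{3/2}}{|x-y|}\d y\lesssim1,\qquad
\int\frac{D^{-2}\,\d y}{|x-y|^2}\lesssim\frac1{D(x)},\qquad
\int\frac{Dd^{-2}\,\d y}{|x-y|^2}\lesssim\frac{D(x)}{d(x)}.
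\end{equation}

The forms $\omega_i=\theta\wedge\d x^i-V*\d x^i$ are parallel, and we orient so that they are self-dual. The circle-invariant anti-self-dual forms are $\sigma(a)=\theta\wedge a+V*a$, where $a$ is a vector field on $\R^3$. They satisfy
\begin{equation}\label{dsigma}
\d\sigma(a)=-\theta\wedge\d a+V^{-1}\Div(V^2a)\,\d x^1\wedge\d x^2\wedge\d x^3.
\end{equation}
Circle-invariant trace-free tensors correspond to triples $a^1,a^2,a^3$ through
$$\hh[a^i]=-\sum_{i,c}\omega_i(\cdot,e_c)\,\sigma(a^i)(\cdot,e_c),$$
where $e_0,\dots,e_3$ is dual to $V^{-1/2}\theta,V^{1/2}\d x^i$. We have $|\hh[a^i]|^2=4\sum|a^i|^2$ and $\hh[a^i](e_0,e_0)=-\sum a^i_i$. A computation in this frame shows that the trace-free Hessian of a function $u(x)$ is
\begin{equation}\label{hess}\mathring\nabla^2u=\hh\Big[\frac{\Delta_xu}{4V}\,\p x^i-\p\Big(\frac{\p_iu}{2V}\Big)\Big].
\end{equation}

On a hyperk\"ahler four-manifold, $\J$ acts on the trace as $\Delta$. On each of the three anti-self-dual components it acts as minus the Hodge Laplacian. By \eqref{dsigma}, the Hodge energy of $\sigma(a)$ is $2\int|\curl a|^2+V^{-4}(\Div V^2a)^2\,\d x$. Hence $\J\hh[a^i]=-\hh[F^i/V]$ if and only if each $a=a^i$, $F=F^i$ solves
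\begin{equation}\label{system}
\curl\curl a-V\p b+b\,\p V=F,\qquad\text{where}\quad \Div(V^2a)=V^3b.
\end{equation}

The letter $\mathcal O$ will denote the ring or, in case (S), the pair of poles. Let $m_{\mathcal O}$ be its total weight and $R_{\mathcal O}\in\{1,z\}$ its distance from the origin. Define
$$W_{\mathcal O}=\sum_{p\in\mathcal O}p\,V_p,\qquad\xi_{\mathcal O}=\hh[\p(W_{\mathcal O}^i/V)].$$
Note that $\sum W_{\mathcal O}=xV-\frac12\p\phi$. On the $\frac18$-neighborhood of $\mathcal O$ put $y_{\mathcal O}=W_{\mathcal O}-xV$, and on the $\frac18$-neighborhood of the rest of $P$ put $y_{\mathcal O}=W_{\mathcal O}$.

\begin{lem}\label{modes}
The tensors $\xi_{\mathcal O}$ are smooth, trace-free and divergence-free, and $\J\xi_{\mathcal O}=0$. Moreover:
\begin{enumerate}
\item $\sum\xi_{\mathcal O}=\nabla^2\phi-g_0$ and $\int\ip{\xi_{\mathcal O},\xi_{\mathcal O'}}=4\pi m_{\mathcal O}R_{\mathcal O}^2\delta_{\mathcal O\mathcal O'}$.
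\item $|\xi_{\mathcal O}|\lesssim m_{\mathcal O}(1+|x|)^{-1}D^{-1}$, except that $|\xi_{\rm poles}|\lesssim\e D^{-2}$ near the poles.
\item $|\p y_{\mathcal O}|\leq CV$. The mean of $y_{\mathcal O}$ over $\{|x-p|=\e\}$ is a multiple of $p$. This multiple is bounded away from $0$ and $\infty$ if $p\in\mathcal O$, and is $O(\e)$ otherwise.
\item The vector field $Y_{\mathcal O}=-2\sum y^i_{\mathcal O}\nabla x^i$ is smooth, and $|Y_{\mathcal O}|+|\xi_{\mathcal O}-\frac12L_{Y_{\mathcal O}}g_0|$ is $\lesssim1$. Near the ring it is $\lesssim m_{\mathcal O}$.
\end{enumerate}
\end{lem}
\begin{proof}
If $u$ is harmonic, then $\Div(V^2\p(u/V))=0$, so $\sigma(\p(u/V))$ is closed. Item (2) follows by differentiation. In particular, the forms defining $\xi_{\mathcal O}$ are bounded and harmonic, so they extend smoothly over $P$.

The first identity in (1) is \eqref{hess}. For the second, integrate $\Delta_x(V_pV_q/V)=2V\p(V_p/V)\cdot\p(V_q/V)$. The fluxes at $P$ and at infinity give
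$$\int\p(V_p/V)\cdot\p(V_q/V)\,V\d x=\pi(m_p\delta_{pq}-m_pm_q),$$
and we use $\sum_{\mathcal O}m_pp=0$.

Near $\mathcal O$, the function $y_{\mathcal O}$ equals $-\frac12\p\phi$ minus the other $W$, if there is one. The mean of $\p\phi$ about $p$ is $(\frac2\pi+o(1))p$ on the ring and $((1+z^2)^{-1/2}+o(1))p$ at a pole. Also $W_{\rm ring}=0$ on the axis, and $W_{\rm poles}=O(\e)$ with all derivatives near the ring. This gives (3), where the direction of the mean is forced by the stabilizer of $p$. Finally, \eqref{hess} gives $\hh[y^i\p V^{-1}]=-2\sum y^i\nabla^2x^i$, and $\sum\p_i\phi\,\nabla x^i=\nabla\phi$ is smooth. This gives (4).
\end{proof}

Fix a bump function $\chi\geq0$ supported in $[\frac12,1]$, and put
$$Z_{\mathcal O}=\e^{-1}\sum_{p\in\mathcal O}\chi(|x-p|/\e)\,\xi_{\mathcal O}.$$
On its support $|\p V|\geq c/\e$, so $|\xi_{\mathcal O}|\gtrsim\e^{-1}$ there by Lemma \ref{modes}(3). Consider the matrix
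\begin{equation}\label{matrix}
\mathsf M_{\mathcal O\mathcal O'}=\frac{\e}{m_{\mathcal O}}\int\ip{\xi_{\mathcal O},Z_{\mathcal O'}}.
\end{equation}
Its entries are $\lesssim1$, its diagonal entries are $\gtrsim1$, and $|\mathsf M_{\rm ring,poles}|\lesssim\e$. Hence $|\mathsf M^{-1}|\lesssim1$.

\begin{prop}\label{GHinv}
Fix $R_0\geq4$. Let $S$ be admissible and supported in $\{|x|\leq2R_0\}$, with $\rho^2|S|_{0,\alpha}\leq1$. There are an admissible $h$ and numbers $c_{\mathcal O}$, depending linearly on $S$, with
$$\J h=S+\sum c_{\mathcal O}Z_{\mathcal O},\qquad|c_{\mathcal O}|\lesssim1,\qquad|h|_{2,\alpha}\lesssim(1+|x|)^{-19/20}.$$
\end{prop}
\begin{proof}
We treat three parts of $S$ separately.

\emph{The part with zero circle average.} Comparing the length of a fiber with $\rho$, any $h$ with zero average satisfies
\begin{equation}\label{osc}
|h|\leq\frac{C\e}{Vd}\,\sup_{\rm fiber}(|h|+\rho|\nabla h|).
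\end{equation}
We claim that if such an $h$ vanishes on $\{|x|=R\}$, with $R$ large, then on $\{|x|\leq R\}$
$$\sup(1+|x|)|h|\leq C\sup(1+|x|)\rho^2|\J h|.$$
Otherwise there is a sequence on which the left side is $1$ and the right side tends to $0$. By \eqref{osc} and gradient estimates, the supremum is attained within a bounded rescaled distance of a point of $P$. In the limit we get a bounded $h\neq0$ with zero average and $\J h=0$ on Taub--NUT. Iterating \eqref{osc} shows that it decays faster than any power. So its trace vanishes, and its anti-self-dual components are closed by integration by parts. The Lie derivative of each component along the circle action is anti-self-dual and has a rapidly decaying primitive, so it vanishes by Stokes' theorem. Thus $h$ equals its average, a contradiction. We now solve Dirichlet problems and let $R\to\infty$. The same estimate shows that the limit is unique.

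\emph{The invariant trace.} Let $\N$ be convolution with $(4\pi|x|)^{-1}$. We take $\tr h=-\N(V\tr S)$ and apply \eqref{pot}.

\emph{The invariant trace-free part.} Lemma \ref{modes}(2) gives $\int D^{-2}|\xi_{\mathcal O}|\lesssim m_{\mathcal O}/\e$. By \eqref{matrix} there are $|c_{\mathcal O}|\lesssim1$ which make $S+\sum c_{\mathcal O}Z_{\mathcal O}$ orthogonal to every $\xi_{\mathcal O}$. Write this tensor as $-\hh[F^i/V]$, so that $|F|\lesssim VD^{-2}$. We solve \eqref{system} explicitly. The index $i$ is suppressed, and $b,\nu,\psi$ below are $\R^3$-valued and equivariant under $\mathsf D\times\{\pm1\}$. Define
$$\nu=F\cdot\p V^{-1},\qquad b=\N(V^{-1}\Div F)=\N(\Div(F/V))-\N\nu.$$
Then
$$b(p)=-\frac1{2\pi m_p}\int F\cdot\p(V_p/V)\,\d x.$$
By symmetry $b(p)$ is a multiple of $p$, so the orthogonality gives $b(p)=0$ for all $p\in P$.

We next show that on bounded sets
\begin{equation}\label{best}
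|b|\lesssim D^{-1}(d/D)^{1/2}.
\end{equation}
By \eqref{pot}, $|\N\Div(F/V)|\lesssim D^{-1}$. Let $\mathcal T$ be the $\frac18$-neighborhood of the unit circle. Outside $\mathcal T$ we have $|\nu|\lesssim D^{-2}(1+\e/(dD))$. This part of $\nu$ has $L^1$ norm $\lesssim1$ and potential $\lesssim D^{-1}$.

In $\mathcal T$ we only have $|\nu|\lesssim D^{-2}d^{-1}$, and we need a cancellation. Divide $\mathcal T$ into the cells $\mathcal T_p$ of points nearest to the ring point $p$. By symmetry $\int_{\mathcal T_p}\nu=A\e p$ for a number $A$. Orthogonality to $\sum\xi_{\mathcal O}=\hh[\p(x^i-\p_i\phi/2V)]$, together with \eqref{basic}, gives
$$\Big|\int\nu\cdot\p\phi\,\d x\Big|\leq C\int|F|\,\d x\lesssim1.$$
On $\mathcal T_p$, the vector $\p\phi$ differs from its mean $(\frac2\pi+o(1))p$ by $\lesssim D$, and $\int D|\nu|\lesssim1$. Therefore $|A|\lesssim1$. For $y\in\mathcal T_p$ we have
$$\big||x-y|^{-1}-|x-p|^{-1}\big|\leq d(y)\big(|x-y|^{-2}+|x-p|^{-2}\big).$$
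So, if $d(x)\geq\e/2$, the potential of $\nu|_{\mathcal T}$ at $x$ is
$$\lesssim|A|V+\int\frac{D^{-2}\,\d y}{|x-y|^2}+\sum_p\frac{\e}{|x-p|^2}\lesssim D^{-1}.$$
On the ball $|x-p|\leq\e$ we have $|F/V|\lesssim\e^{-2}$ and $|\nu|\lesssim\e^{-2}d^{-1}$. The scaled $W^{1,6}$ estimate for $b$, together with $b(p)=0$, now proves \eqref{best}.

Put
$$a_0=\N(F-2b\,\p V),\qquad\psi=2\N(\p V\cdot a_0).$$
By \eqref{pot} and \eqref{best}, $|a_0|\lesssim1$ and $|\p\psi|\lesssim D/d$ on bounded sets. At infinity $b$, $a_0$, $\psi$ and $|x|\p\psi$ are $\lesssim|x|^{-1}\log^2|x|$. The field $F+V\p b-b\,\p V$ is divergence-free away from $P$ and locally in $L^{3/2}$, so it is divergence-free everywhere. Hence $\Div a_0-Vb$ is harmonic, and it vanishes because it decays. It follows that for any constants $t_{\mathcal O}$,
$$a=a_0+\p\Big(\frac{\psi+\sum t_{\mathcal O}W_{\mathcal O}}V\Big)$$
solves \eqref{system} away from $P$.

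By Lemma \ref{modes}(3) and symmetry, we may choose $|t_{\mathcal O}|\lesssim1$ so that $\psi+\sum t_{\mathcal O}y_{\mathcal O}$ has mean zero on each sphere $|x-p|=\e$. Its gradient is $\lesssim D/d$, so it is $\lesssim D(1+\log(D/d))$. Since $\p(xV/V)$ is bounded, \eqref{basic} gives $|a|\lesssim1+\log(D/d)$. Logarithmic point singularities are removable in dimension four, and local elliptic estimates finish the proof.
\end{proof}

\subsection{The bubbles}
In case (S), let $Y$ be the Riemannian Schwarzschild manifold $\R^2\times\mathbb S^2$, with metric
$$F\d\tau^2+F^{-1}\d r^2+r^2g_{\mathbb S^2},\qquad F=1-2m/r,\quad m=\tfrac14,\quad\tau\in\R/2\pi\mathbb Z.$$
It has a free isometric involution $\iota$, which reverses $\tau$ and is antipodal on $\mathbb S^2$.

In case (E), let $Y$ be the simply connected Atiyah--Hitchin manifold. We use the following facts, see \cite{AH,GM} and \cite[\S3]{Fos}. It is complete and hyperk\"ahler and retracts onto $\mathbb S^2$. The group $SO(3)$ acts isometrically and rotates the K\"ahler forms. A double cover of the end is, equivariantly, the circle bundle of degree two over the exterior of a ball in $\R^3$. The deck transformation $\iota$ covers $x\mapsto-x$ and reverses the connection $\theta$. After scaling so that $\theta$ has period $2\pi$, the metric is $(1-|x|^{-1})^{-1}\theta^2+(1-|x|^{-1})\d x^2$ up to exponentially decaying terms.

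In both cases, then, the metric on the end has the form
\begin{equation}\label{end}
U^{-1}\theta^2+U\d x^2+O(|x|^{-2}),\qquad U=1+\frac{q_0+\mu}{2|x|},\qquad\d\theta=*\d\frac{q_0}{2|x|},
\end{equation}
where $(q_0,\mu)=(0,1)$ in case (S) and $(q_0,\mu)=(2,-4)$ in case (E). We use the scale $\rho=1+|x|$, with $|x|$ extended to a bounded function on the compact part of $Y$.

\begin{lem}\label{bubble}
Consider tensors on $Y$ which are invariant under a Klein four-group in $SO(3)$ and, in case (S), also under the circle action and $\iota$. On these, $\J$ is an isomorphism between the spaces with norms $\sup\rho^{1/10}|h|_{2,\alpha}$ and $\sup\rho^{2+1/10}|S|_{0,\alpha}$.
\end{lem}
\begin{proof}
The rough Laplacian is an isomorphism, by the maximum principle with a barrier asymptotic to $|x|^{-1/10}$. Since $|\Rm|=O(\rho^{-3})$, the operator $\J$ is Fredholm of index zero and elements of its kernel are $O(\rho^{-1})$. Their trace and divergence are harmonic and decay, so they vanish. We drop the invariance under the four-group and show that the kernel is a sum of three-dimensional representations of $SO(3)$. This suffices, as these contain no invariant vector.

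In case (E), the anti-self-dual components $\sigma$ of $h$ are closed, by integration by parts. On the end, the part of $\sigma$ with zero circle average decays faster than any power, by \eqref{osc}. By \eqref{dsigma}, up to such terms the average corresponds to $\p(u/U)$, where $u$ is harmonic and grows sublinearly. Hence $\sigma=O(\rho^{-2})$. We now argue as in \cite{Hit}. For a generator $K$ of $SO(3)$, the form $L_K\sigma=\d(i_K\sigma)$ is anti-self-dual. The integral of $i_K\sigma\wedge L_K\sigma$ over $\{\rho=R\}$ is $O(R^{-1})$, so $L_K\sigma=0$. Thus $h$ transforms like the K\"ahler forms.

In case (S), $h$ is a static solution of the linearized Einstein equations. We may assume that it is built from a spherical harmonic $\mathsf Y$ of degree $l\neq1$.

Suppose $l\geq2$. We pass to the Regge--Wheeler gauge \cite{RW}, in the covariant form of \cite{GeS}. The gauge vector field is a differential expression in $h$, so smoothness and the $O(r^{-1})$ decay are preserved. The odd part is then $r^2A\odot*\d\mathsf Y$, where $A=O(r^{-2})$ is a one-form on $\R^2$ with
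$$\d^*(r^4\d A)+(l-1)(l+2)r^2A=0.$$
Integration by parts gives $A=0$. The even part is
$$\big(H(F^{-1}\d r^2-F\d\tau^2)+2H_1\d\tau\,\d r+Kr^2g_{\mathbb S^2}\big)\mathsf Y,$$
and the static equations (see \cite{RW,Hin}) include
$$(FH_1)'=0,\qquad(r^2FH')'=\Big(l(l+1)+\frac{4m^2}{r^2F}\Big)H,\qquad K'=H'+\frac{F'}FH.$$
Smoothness at $r=2m$ gives $H_1=0$ and $H(2m)=0$. Then $H=0$ by the maximum principle, and $K=0$ by decay. So the original $h$ is $L_Wg$, with $W$ bounded. As $\beta h=0$, the field $W$ is harmonic. By the maximum principle it suffices to see that $W$ decays. Its components in the asymptotic frame are functions of $x$ with $\Delta_xW=O(r^{-3})$, so they converge to constants. These constants transform in degrees $0$ and $1$, and hence vanish.

Suppose $l=0$. By $\iota$-invariance, $h=2uF\d\tau^2+2vF^{-1}\d r^2+2kr^2g_{\mathbb S^2}$. After subtracting $L_{kr\p_r}g$, the linearized Birkhoff theorem gives constants $c,\dot m$ with
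$$u=c+\frac{mk-\dot m}{r-2m},\qquad u+v=c+(rk)'.$$
Decay gives $c=0$, and then $u+v+2k=0$ gives $k=k_0r^{-3}$. At $r=2m$, boundedness of $u$ gives $\dot m=mk$ and so $u=mk'=-\frac32k$. Smoothness there requires $u=v=-k$. Hence $h=0$.
\end{proof}

\section{The construction}\label{S3}
We treat the cases (S) and (E) together, with
$$\lambda=\Lambda\mu\e,\qquad\tfrac12\leq\Lambda\leq2.$$
The parameters are $\Lambda$ and, in case (S), also $z$.

\subsection{The approximate solitons}
Let $v_0=\sum_{p\neq0}V_p(0)=\frac12+O(\e)$, and let $g_c$ be the Gibbons--Hawking metric of $v_0+q_0\e/(2|x|)$. We identify the circle bundles of $g_0$ and $g_c$ near $x=0$ by radial parallel transport from the origin. By symmetry, $g_0-g_c=O(|x|^2)$. Let $g_Y$ be the metric of $Y$ multiplied by $\e^2/v_0$, with $x$ rescaled by $\e/v_0$. By \eqref{end},
\begin{equation}\label{mass}
g_Y-g_c=\frac{\mu\e}{2v_0|x|}\,T+O\Big(\frac{\e^2}{|x|^2}\Big),\qquad T=-V^{-1}\theta^2+V\d x^2,
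\end{equation}
for $C\e\leq|x|\leq\frac18$, up to an error $O(\e|x|)$. Define $\bar g=g_Y$ where $|x|\leq\sqrt\e$, and elsewhere
$$\bar g=g_c+\chi_1(g_Y-g_c)+\chi_2(g_0-g_c),\qquad\bar X=\lambda\chi_2\nabla^{g_0}\phi,$$
with $\bar X=0$ where $|x|\leq\sqrt\e$. Here $\chi_1$ falls from $1$ to $0$ on $\frac1{16}\leq|x|\leq\frac18$, and $\chi_2$ rises from $0$ to $1$ on $\sqrt\e\leq|x|\leq2\sqrt\e$. Thus $\bar g=g_0$ for $|x|\geq\frac18$.

The Gibbons--Hawking metric of $1/(2|x|)$ is the flat metric on $\HH/\mathbb Z_N$, where $|q|^2=2|x|$. Radial parallel transport from infinity identifies the end of $g_0$ with it, so that the metrics differ by $O(|x|^{-2})$. We can arrange that $\iota$ is left multiplication by $j$. The group $G$ is then generated by $\iota$, the left circle action and right multiplication by the lifts of $\mathsf D$. In the region $\frac1{200}\leq|\lambda x|\leq\frac1{100}$ we interpolate from $(g_0,\lambda\nabla\phi)$ to the flat metric and the field $\lambda q\cdot\p_q$.

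In case (S) this gives a smooth manifold on which $G$ acts, with $\iota$ acting freely. We pass to the quotient by $\iota$ at the end. In case (E), we first divide $\{|x|>C\e\}$ by $\iota$ and then attach the compact part of $Y$. Here $G'$ is generated by $\iota$ and those lifts of $\mathsf D$ which agree near the origin with the action on $Y$. Computations away from the compact part of $Y$ are done on the double cover. In both cases the quotient has end $(\HH\setminus B)/\Gamma_n$. Counting the fixed points of the circle action, its Euler characteristic is
\begin{equation}\label{euler}
\tfrac12(N+2)=n+1\quad\text{in case (S)},\qquad\tfrac12(N-2)+2=n+1\quad\text{in case (E)}.
\end{equation}

Redefine $\rho=\e+|x|$ on $|x|\leq\frac14$, and let
$$w=(\e+|x|)^{-1/10}\quad\text{for }|x|\leq1,\qquad w=\max(|x|^{-1},\e)^{9/10}\quad\text{for }|x|\geq1.$$
On the flat end we use the self-similar extension of Cartesian components. For $\lambda t<0$ put
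$$\hat h(y,t)=h(q),\qquad\hat S(y,t)=\frac{S(q)}{-2\lambda t},\qquad q=\frac y{\sqrt{-2\lambda t}}.$$
Then $\Delta h-\lambda q\cdot\p_qh=S$ becomes $(\Delta-\p_t)\hat h=\hat S$. With parabolic H\"older norms on $\{1\leq|y|\leq2,\ |t|\leq1,\ \lambda t<0\}$, define for admissible tensors
\begin{align*}
\|h\|_2&=\sup_{|\lambda x|\leq10}w^{-1}|h|_{2,\alpha}+\e^{-9/10}\|\hat h\|_{C^{2,\alpha}},\\
\|S\|_0&=\sup_{|\lambda x|\leq10}w^{-1}\rho^2|S|_{0,\alpha}+\e^{-9/10}\|\hat S\|_{C^{\alpha}}.
\end{align*}
The two kinds of norm are equivalent where they overlap. If $\|h\|_2<\infty$, then $\hat h(\cdot,0)$ exists and is homogeneous of degree zero.

We have
\begin{equation}\label{error}
\|\mathcal S(\bar g,\bar X)\|_0\lesssim\e.
\end{equation}
Indeed, $\mathcal S(\bar g,\bar X)$ is $O(\e)$ for $|x|\leq\sqrt\e$ and $O(1)$ for $\sqrt\e\leq|x|\leq2\sqrt\e$. It is $O(\e/|x|)$ from there to $|x|=\frac18$. Then it equals $\lambda\sum\xi_{\mathcal O}$, which is estimated in Lemma \ref{modes}. In the outer interpolation region it is $O(\e^2\rho^{-2})$, and beyond that it vanishes.

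\subsection{Solving modulo the obstructions}
Let $X_1=\e^{9/10}\lambda\chi(|\lambda x|/2)\,q\cdot\p_q$. We look for solutions of the form
$$g=\bar g+h,\qquad X=\bar X+\kappa X_1-\beta_{\bar g}h.$$
In case (E) we take $\kappa=0$ and prescribe the behavior at infinity. For this we are given a smooth $G$-invariant tensor $H$ on the flat cone whose components are homogeneous of degree zero, with
\begin{equation}\label{Hsmall}
\|H\|_{C^{10}(\mathbb S^3)}\lesssim\e^{19/10}.
\end{equation}

\begin{prop}\label{solve}
For large $n$ there is a solution $(h,\kappa,c_{\mathcal O})$ of
\begin{equation}\label{modeq}
\mathcal S(g,X)=\sum c_{\mathcal O}Z_{\mathcal O},\qquad\|h\|_2+|\kappa|+\sum|c_{\mathcal O}|\lesssim\e,
\end{equation}
which depends continuously on the parameters. In case (E), $\hat h(\cdot,0)=H$.
\end{prop}
\begin{proof}
The linearization of $-2\mathcal S$ is
$$\mathcal A(h,\kappa)=\Delta_Lh-L_{\bar X}h+2\lambda h-\kappa L_{X_1}\bar g.$$
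We construct a right inverse of norm $\lesssim1$ for $(h,\kappa,c)\mapsto\mathcal A(h,\kappa)-\sum c_{\mathcal O}Z_{\mathcal O}$. In case (E) it will satisfy $\kappa=0$ and $\hat h(\cdot,0)=0$. Let $\|S\|_0\leq1$, and fix a small $r_0$ and a large $R_0$.

Let $S_1$ be $S$, cut off on $r_0\leq|x|\leq2r_0$ so as to keep the inner part. The scaled form of Lemma \ref{bubble} gives $h_1$ with $\J_{g_Y}h_1=S_1$ and $|h_1|_{2,\alpha}\leq Cw$. We cut $h_1$ off on $2r_0\leq|x|\leq4r_0$. Replacing $\J_{g_Y}$ by $\mathcal A$ causes an error of norm at most $C(r_0^2+\e)$.

Let $S_2$ be $S$, cut off on $R_0\leq|x|\leq2R_0$ so as to keep the outer part, and regard it as a tensor on $\HH$. Then
$$|\hat S_2|\leq C\e^{9/10}|y|^{-2}\big(1+(|t|/|y|^2)^{9/10}\big).$$
In case (E) we solve $(\Delta-\p_t)\hat h_2=\hat S_2$ by Duhamel's formula from $t=0$.

In case (S), the mean of $S_2$ against $e^{-\lambda|q|^2/2}$ is a multiple of the identity, by symmetry. The mean of $L_{X_1}\bar g$ is a positive multiple, as one sees by integrating its trace by parts. So there is $|\kappa|\leq C$ for which $S_2+\kappa L_{X_1}\bar g$ has mean zero, and we apply Duhamel's formula from $t=-\infty$ to this source. Let $\mathsf K$ be the heat kernel and normalize $|y|^2+|t|=1$. For $t'\leq-4$ the vanishing mean lets us replace $\mathsf K(y-y',t-t')$ by $\mathsf K(y-y',t-t')-\mathsf K(y',-t')$. This gains a factor $|t'|^{-1/2}$, so the integral converges.

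In both cases $\hat h_2$ is invariant under parabolic dilations, and
$$|\hat h_2|\leq C\e^{9/10}\big(1+(|t|/|y|^2)^{9/10}\big),$$
because $|y|^{-19/5}$ has Newton potential $C|y|^{-9/5}$ on $\R^4$. Schauder estimates give the corresponding H\"older bounds. We cut $h_2$ off on $R_0/4\leq|x|\leq R_0/2$. Replacing the flat operator by $\mathcal A$ causes an error of norm at most $C(R_0^{-2}+\e)$.

We fix $r_0$ and $R_0$ so that these two errors have total norm at most $\frac14$. What is left of $S$, including the commutators with the cutoffs, has bounded norm and is supported in $r_0\leq|x|\leq2R_0$. We apply Proposition \ref{GHinv} to it, and cut the solution off at $|x|\sim\e^{1/4}$ and at $|x|\sim\e^{-1/2}$. Comparing $(1+|x|)^{-19/20}$ with $w$, the new commutators have norm $\lesssim\e^{1/40}$. Between the cutoffs, $\rho^2(\mathcal A-\J_{g_0})$ has scale-invariant coefficients $\lesssim\e/|x|+\e(1+|x|)\lesssim\e^{1/2}$. So the total error is at most $\frac12$, and a Neumann series gives the right inverse.

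The nonlinear part of $\mathcal S$ does not involve $\bar X$. On the ball of radius $\varrho$ it has Lipschitz constant $\lesssim\varrho\sup w\leq\varrho\e^{-1/10}$. In case (E) we write $h$ as the sum of $H$, cut off on $1\leq|\lambda x|\leq2$, and a new unknown. The first summand has norm $\lesssim\e$ by \eqref{Hsmall}. By \eqref{error}, the contraction mapping principle now gives \eqref{modeq}.

For continuity, identify the manifolds for nearby parameters by equivariant diffeomorphisms which are dilations near infinity. The operators then vary continuously in norm. Right inverses obeying a given bound form a convex set, so we may choose them continuously by a partition of unity.
\end{proof}

By elliptic regularity $h$ is smooth, and $|h|_{j,\alpha}\lesssim\e w$ on $|\lambda x|\leq10$ for each $j$.

\subsection{The balancing condition}
\begin{prop}\label{balance}
Uniformly in the parameters, the solution of \eqref{modeq} satisfies
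$$\sum_{\mathcal O'}c_{\mathcal O'}\int\ip{\xi_{\mathcal O},Z_{\mathcal O'}}=4\pi\mu\e\,m_{\mathcal O}\big(\Lambda R_{\mathcal O}^2-R_{\mathcal O}^{-1}+o(1)\big).$$
\end{prop}
\begin{proof}
Let $\Omega=\{\e^{1/4}\leq|x|\leq\e^{-1/2}\}$, $k=g-g_0$ and $\xi=\xi_{\mathcal O}$. Operators refer to $g_0$ unless marked otherwise. Let $Q$ be $\Ric(g)$ minus its linearization at $g_0$. On $\Omega$,
\begin{equation}\label{expand}
\sum c_{\mathcal O'}Z_{\mathcal O'}=-\tfrac12\J k+\tfrac12L_{X+\beta k}\,g_0-\lambda g_0+\big(Q+\tfrac12L_Xk-\lambda k\big).
\end{equation}
We pair this with $\xi$ and integrate over $\Omega$.

\emph{The linear terms.} The term $\lambda g_0$ contributes nothing. By Lemma \ref{modes}(1), the field $\lambda\nabla\phi$ contributes $4\pi\lambda m_{\mathcal O}R_{\mathcal O}^2+o(\e m_{\mathcal O})$. As $\Div\xi=0$ and $\J\xi=0$, the other linear terms are boundary integrals. On the outer boundary they are $\lesssim\e m_{\mathcal O}|x|^{-19/10}$.

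On the inner boundary, $k$ equals the leading term of \eqref{mass} up to an error $\lesssim\e|x|^{-1/10}$. That term is annihilated by $\beta$ to leading order, since $T-\frac12(\tr T)g_0=-2V^{-1}\theta^2$. Up to $o(m_{\mathcal O})$, the components of $\xi$ are constant there, and
$$\ip{T,\xi}=-2\xi(e_0,e_0)=2\Div(W_{\mathcal O}/V)=\frac{m_{\mathcal O}}{v_0R_{\mathcal O}}+o(m_{\mathcal O}).$$
The inward flux of $\p(\mu\e/2|x|)$ is $2\pi\mu\e$. So the boundary terms add up to
$$-\frac12\cdot\frac{2\pi\mu\e}{v_0}\cdot\frac{m_{\mathcal O}}{v_0R_{\mathcal O}}+o(\e m_{\mathcal O})=-\frac{4\pi\mu\e m_{\mathcal O}}{R_{\mathcal O}}+o(\e m_{\mathcal O}).$$
It remains to show that the last bracket in \eqref{expand} contributes $o(\e m_{\mathcal O})$.

\emph{A first estimate.} The bracket is $\lesssim\e^2|x|^{-4}$ for $|x|\leq\frac14$ and $\lesssim\e^2|x|^{-9/10}$ for $|x|\geq4$. These regions contribute $\lesssim\e^{7/4}m_{\mathcal O}$. On $\mathcal U=\{\frac14\leq|x|\leq4\}$ it is $\lesssim\e^2D^{-2}$ and contributes $\lesssim\e m_{\mathcal O}$. This is not yet enough, but by \eqref{matrix} it shows that $|c_{\mathcal O}|\lesssim\e^2$.

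\emph{The Bianchi identity.} Applying $\beta_g$ to \eqref{modeq} gives
$$\Delta_gX+\Ric_g(X)=2\sum c_{\mathcal O}\beta_gZ_{\mathcal O}.$$
On $\mathcal U$, both $\Ric_g$ and the right side are $\lesssim\e D^{-2}$, and $|X|\lesssim\e$ near $\p\mathcal U$. By \eqref{pot} and Schauder estimates, the Newton potential of a cutoff of $VD^{-2}$ is a function $0\leq u\lesssim1$ with $\Delta_gu\leq-\frac12D^{-2}$ on $\mathcal U$. The maximum principle gives $\sup|X|\lesssim\e+\e\sup|X|$. Hence $|X|_{2,\alpha}\lesssim\e$ on $\mathcal U$, and \eqref{modeq} improves to $|\Ric_g|_{1,\alpha}\lesssim\e D^{-1}$.

It follows that $|L_Xk|+|\lambda k|\lesssim\e^2D^{-1}$ on $\mathcal U$, so these terms contribute $\lesssim\e^2m_{\mathcal O}$. Also $\beta$ annihilates the linearized Ricci tensor, and so
$$|\beta Q|=|(\beta-\beta_g)\Ric_g|\lesssim\e^2D^{-2}.$$
For a vector field $Y$ with compact support in $\mathcal U$, we integrate by parts and use $\tr\xi=0$ to get
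\begin{equation}\label{parts}
\Big|\int_{\mathcal U}\ip{Q,\xi}\Big|\leq\int_{\mathcal U}|\beta Q||Y|+C\int_{\mathcal U}|Q|\,|\xi-\tfrac12L_Yg_0|.
\end{equation}
Near the ring, let $Y$ be $Y_{\mathcal O}$, cut off at unit scale. By Lemma \ref{modes}(4), the ring and the region at unit distance from $P$ contribute $\lesssim\e^2m_{\mathcal O}$. If $\mathcal O$ is the ring, we take $Y=0$ near the poles, and they contribute $\lesssim\int\e^2D^{-3}\lesssim\e^2$.

\emph{The poles.} Suppose that $\mathcal O$ is the pair of poles, so that we need an error $o(\e^2)$. Near a pole, let $Y$ be $Y_{\mathcal O}$, cut off on $\sqrt\e\leq d\leq2\sqrt\e$. All terms of \eqref{parts} are then $\lesssim\e^{5/2}$, except for the one containing the derivative of the cutoff. That one is $\lesssim\e\sup|Q|$, with the supremum taken over this annulus.

The frame components $u$ of $k$ are functions of $x$ with $|u|_{4,\alpha}\lesssim\e$. On $\e^{3/4}\leq d\leq\e^{1/4}$, equation \eqref{modeq} gives
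$$|\Delta_xu|\lesssim\e d^{-2}(d+\e/d)\lesssim\e^{5/4}d^{-2}.$$
So $u$ is within $\lesssim\e^{5/4}$ of a harmonic function on this region. That function is $\lesssim\e$, so its oscillation on $d\sim\sqrt\e$ is $\lesssim\e^{5/4}$. By interpolation, $d|\nabla k|+d^2|\nabla^2k|\lesssim\e^{9/8}$ there. As $Q$ is built from $k*\nabla^2k$, $\nabla k*\nabla k$ and $\Rm*k*k$, we get $|Q|\lesssim\e^{9/8}$ on the annulus. The last term is therefore $\lesssim\e^{17/8}$.
\end{proof}

\subsection{The case where $\lambda>0$}\label{shr}
The map $(\Lambda,z)\mapsto(\Lambda-1,\Lambda z^2-z^{-1})$ has a single zero on $[\frac12,2]^2$, and this zero is interior and non-degenerate. By Proposition \ref{balance}, degree theory and the invertibility of \eqref{matrix}, for large $n$ there are parameters for which both $c_{\mathcal O}$ vanish. This gives a complete shrinking soliton.

On the far end, $\hat g$ solves the Ricci--DeTurck flow with flat background. Parabolic regularity shows that it is smooth up to $t=0$ and that $H=\hat h(\cdot,0)$ satisfies \eqref{Hsmall}. Let $g_C$ be the flat metric plus $H$. We integrate the DeTurck vector field starting from $t=0$. The resulting diffeomorphisms commute with parabolic dilations and are defined where $|y|^2/|t|$ is large. They give an identification of the end in which $X$ is exactly $\lambda$ times the Euler field $q\cdot\p_q$, and in which $g_t$ extends smoothly to $t=0$ with value $g_C$.

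The curvature is bounded, so by Naber's theorem \cite[Theorem 1.2]{Nab} there is a function $f$ with $\Ric+\nabla^2f=\lambda g$. By averaging we may take $f$ to be $G$-invariant. Then $K=X-\nabla f$ is a $G$-invariant Killing field, and we claim that it is zero. At a ring point $p$, which is an isolated fixed point of the circle action, $K$ vanishes. The two-form $\nabla K(p)$ is invariant under the stabilizer of $p$. This group acts on the $\omega_i$ as a Klein four-group. Among the anti-self-dual forms, the circle fixes only the line spanned by its own generator, and this line is reversed by the lift of a reflection. So $\nabla K(p)=0$, and $K=0$.

Thus $X=\nabla f$. In the limit $t\to0$, the Euler field is a homothetic field of $g_C$ whose dual one-form is closed. Hence $g_C$ is a Riemannian cone, and the Euler field is its radial field $r\p_r$. We let $C_n$ be the quotient by $\iota$. The quotient of the soliton by $\iota$ is smooth, and with \eqref{euler} this proves Theorem \ref{T1}(1).

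\subsection{The case where $\lambda<0$}
We apply Proposition \ref{solve} in case (E) with the tensor $H$ just found. It is invariant under the whole of $G$, and the group $G$ at infinity is the same in both cases, because the two rings have the same number of points. This is the reason for including the poles in case (S). By Proposition \ref{balance} and the intermediate value theorem, $c_{\rm ring}=0$ for some $\Lambda$. The resulting expander has $\hat g(\cdot,0)=g_C$. As these initial data are smooth, so is $\hat g$ up to $t=0$. Integrating the DeTurck field as before proves Theorem \ref{T1}(2a).

\subsection{The second expander}
Write the flat metric on $\HH/\mathbb Z_N$ as $\d s^2/2s+2s\theta^2+2s\check g$, where $s=|q|^2/2$ and $\check g$ is the round metric of curvature $4$ on $\mathbb S^2$. For $s\geq s_0=N-2$ put
$$\zeta=s-s_0,\qquad E=e^{-\zeta},\qquad\Theta=2s-\frac{2s_0^2}sE,\qquad g_F=\frac{\d s^2}\Theta+\Theta\,\theta^2+2s\check g.$$
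Then $\Theta'+\Theta/s+\Theta=2s+4$, $\Theta(s_0)=0$ and $\Theta'(s_0)=2N$. This is the expander of \cite{FIK} on the line bundle of degree $-N$ over $\mathbb{CP}^1$ which is asymptotic to the flat cone. It has $\lambda=-1$ and $X=-\nabla s$. The map $\iota$ acts freely and isometrically, and the quotient is a plane bundle over $\R\mathbb P^2$. We work with $\iota$-invariant tensors.

For $g=g_F+h$ and $X=-\nabla s-\beta h$, the linearization of $-2\mathcal S$ is $\J_s=\J+\nabla_{\nabla s}$. We first invert it. The fiber plane has curvature $K=-\Theta''/2$, and the other components of the curvature are $O(K/s)$. The curvature tensor of the fiber plane alone acts on tensors with eigenvalues $K$, $0$ and $-K$. The top one is simple, with the fiber metric as eigenvector, and the other components do not change it to first order. So the largest eigenvalue of $2\Rm$ is at most
$$\mathsf U=\frac{2s_0^2E}s\Big(1+\frac2s+\frac C{s^2}\Big).$$
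On functions of $s$, the drift Laplacian is $\mathcal D=\Theta\p_s^2+(2s+4)\p_s$. We compute
\begin{align*}
(\mathcal D+\mathsf U)E&\leq-4E+4E^2+O(E/N),\\
(\mathcal D+\mathsf U)E^2&=N(4E^2-6E^3)+O(E),\\
(\mathcal D+\mathsf U)s^{-1}&\leq-2s^{-1}+2E+O(E/N).
\end{align*}
Since $-4+5E-\frac32E^2\leq-\frac12$ on $[0,1]$, the function
$$w_F=E+\frac{E^2}{4N}+\frac1{8s}$$
satisfies $(\mathcal D+\mathsf U)w_F\leq-w_F/6$ for large $N$. The function $w_F+1/(100N)$ is also a supersolution. By Kato's inequality, exhaustion and the maximum principle, $\J_sh=S$ has a unique decaying solution whenever $|S|\leq w_F$, and $|h|\leq6w_F$.

We take H\"older norms at the constant scale $N^{-1/2}$. Pulling back by the flow of $\nabla s$ for time $1/N$ turns the equation into a parabolic one on a Ricci flow with curvature $O(N)$, and changes $w_F$ by a bounded factor. The interior Schauder estimate for data which are H\"older in space only \cite{Bra} then gives
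\begin{equation}\label{Finv}
\sup w_F^{-1}|h|_{2,\alpha}\leq C\sup w_F^{-1}|\J_sh|_{0,\alpha}.
\end{equation}

Next we extend $H$ over the zero section. Let $\eta=\e^{19/10}$. Under the map $q\mapsto e^{v}q$, with $v$ a function on $\mathbb S^2$, the $g_C$-lengths of the Euler field and of the generator of the circle action are both multiplied by $e^v$. So we can arrange that the sum of their squares is $2|q|^2$, and \eqref{Hsmall} persists with one derivative fewer. Then
$$H=u\Big(2s\theta^2-\frac{\d s^2}{2s}\Big)+2s\,\theta\odot A+\d s\odot B+2s\check h,$$
where $u,A,B,\check h$ live on $\mathbb S^2$ and are $\lesssim\eta$. Define the smooth tensor
$$H_F=u\,\Pi\Big(\Theta\theta^2-\frac{\d s^2}\Theta\Big)+\Theta\,\theta\odot A+\d s\odot B+2s\check h,\qquad\Pi=1-\frac{\zeta}{e^\zeta-1}.$$
We claim that
\begin{equation}\label{Ferr}
|\J_sH_F|_{0,\alpha}\lesssim\eta\big((1+\zeta)^CE+s^{-1}\big)\lesssim\eta\,w_F.
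\end{equation}
Put $F=1-E$. In an orthonormal frame adapted to $g_F$, let $I$ generate the rotations of the fiber plane. The only large connection coefficient is $\Theta'/(2\sqrt\Theta)$, which multiplies $I$. So on circle-invariant components,
$$\J_s=\mathcal D+\frac{\Theta'^2}{4\Theta}I^2+2\Rm+O(E+s^{-1}),$$
where the last term involves at most two derivatives along $\mathbb S^2$. We have $\Theta=2sF+O(\zeta E)$, with corresponding bounds on derivatives. Hence, for $\zeta\geq1$ and up to the error in \eqref{Ferr}, $\J_s$ acts on the horizontal, mixed and trace-free fiber components of $H_F$ as $2s$ times
$$F\p_\zeta^2+\p_\zeta,\qquad F\p_\zeta^2+\p_\zeta-\frac{E^2}{4F},\qquad F\p_\zeta^2+\p_\zeta-\frac EF.$$
These operators annihilate $1$, $\sqrt F$ and $\Pi$ respectively, which are the profiles of those components up to the same error. They are the components of the Jacobi operator of the cigar soliton times $\R^2$. On unit balls in $\{\zeta\leq2\}$, the metric $Ng_F$ and the rescaled drift agree smoothly with that product up to $O(1/N)$. There $H_F$ agrees with a Jacobi field of the product up to $\lesssim\eta/N$. This proves \eqref{Ferr}.

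We now solve for $g=g_F+H_F+h$. The nonlinear terms evaluated at $H_F$ are $\lesssim N\eta^2w_F$. On the ball of radius $\varrho$ for the norm on the left of \eqref{Finv}, they have Lipschitz constant $\lesssim N(\eta+\varrho)$. Since $N\eta=\e^{9/10}$, the contraction mapping principle gives an expander with $|h|_{2,\alpha}\lesssim\eta w_F$.

For fixed $n$, $h$ and its first two derivatives are $O(s^{-1})$. So the self-similar extension $\hat g$ converges to $g_C$ as $t\to0$, with locally bounded second derivatives. By parabolic regularity it is smooth up to $t=0$, and we conclude as in Section \ref{shr}. This completes the proof of Theorem \ref{T1}.

\section{Flows on closed manifolds}\label{S4}
We now fix $n$, scale the solitons so that $\lambda=\pm\frac12$, and prove Theorem \ref{T2}. Let $Z$ be the connected sum of $k$ copies of the suspension of $\mathbb S^3/\Gamma_n$. Give it a metric $g_*$ which is smooth away from the $2k$ vertices and is isometric to $\{r\leq2\}\subset C_n$ near each of them.

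For each of our solitons, the flow of $X$ extends the identification of the end to an open embedding of the cone minus its vertex. The complement of the image is compact, and we set $r=0$ there. Replacing each vertex of $Z$ by such a compact set gives a closed manifold. We obtain $M$ by using the shrinker at every vertex. We obtain $M_i$ by using the expander (2b) at $i$ vertices and the expander (2a) at the others. Thus $\chi(M_i)=\chi(M)-in$.

On each of these manifolds define, for $|t|\leq\delta$ of the appropriate sign,
$$\tilde g_t=\chi g_t+(1-\chi)\big(g_*-2t\Ric(g_*)\big),$$
where now $\chi=1$ on $\{r\leq1\}$ and $\chi=0$ outside $\{r<2\}$. The error $\p_t\tilde g+2\Ric(\tilde g)$ vanishes on $\{r\leq1\}$, and elsewhere it is smooth and vanishes at $t=0$.

On each soliton choose a smooth function $u\geq1$ which equals $r^2$ at infinity. Put $\rho^2=|t|\,u\circ\psi_t$ near the vertices, and extend $\rho$ as a positive time-independent function elsewhere. Then $\rho^2$ is comparable to $r^2+|t|$ near the vertices, and
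$$|\p_t\rho^2|+|\nabla^2\rho^2|+|\nabla\rho|+\rho^2|\Rm|\leq C.$$
For $p>2$ we use parabolic H\"older norms at scale $\rho$, with weight $\rho^p$ for $h\in C^{2,\alpha}$ and weight $\rho^{p-2}$ for $S\in C^\alpha$. A solution of $(\p_t-\Delta_L)h=S$ satisfies
\begin{equation}\label{kato}
(\p_t-\Delta)|h|\leq C_0\rho^{-2}|h|+|S|,
\end{equation}
with $C_0$ independent of $\delta$ and $p$. We fix $p>2C_0+4$ so that $-p/2$ is not an eigenvalue of $\J_f=\J-\nabla_{\nabla f}$ on $L^2(e^{-f})$ of the shrinker. The spectrum of this operator is discrete, because the curvature is bounded and $\frac14|\nabla f|^2-\frac12\Delta f\to\infty$.

\begin{lem}\label{parab}
On each of the closed manifolds, $\p_t-\Delta_L$ has a right inverse which is bounded in these norms, uniformly for small $\delta$. On $M_i$ its values vanish on $Z_{\rm reg}$ at $t=0$.
\end{lem}
\begin{proof}
Let $S$ have norm one. On $M_i$ we have $\rho^2\geq t$, so for large $K$
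$$(\p_t-\Delta-C_0\rho^{-2})(\rho^2+Kt)^{p/2}\geq\Big(\frac p2(K-Cp)-C_0(1+K)\Big)(\rho^2+Kt)^{p/2-1}\geq\rho^{p-2}.$$
We solve with zero data at time $t_0>0$. By \eqref{kato}, $|h|\leq C\rho^p$. We apply Schauder estimates and let $t_0\to0$ along a sequence. The limit is unique, since the barriers with exponents slightly below $p$ force any homogeneous solution which is $O(\rho^p)$ and vanishes at $t=0$ to be zero.

For $M$, suppose first that $S$ is supported in $\{r\leq\frac12\}$. We solve on the complete shrinker, where by scaling we may take $\delta=1$. With $\tau=-\log|t|$ and $h=|t|\psi_t^*\mathsf h$, the equation becomes
$$\p_\tau\mathsf h=\J_f\mathsf h+\mathsf S,\qquad\|\mathsf S\|_{L^2(e^{-f})}\leq Ce^{-p\tau/2}.$$
Let $\pi$ be the projection onto the finite-dimensional sum of the eigenspaces with eigenvalue above $-p/2$. Fix a finite-dimensional space of smooth compactly supported tensors which $\pi$ maps isomorphically onto this sum. Choose $\mathsf h(0)$ in it with
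$$\pi\mathsf h(0)=-\int_0^\infty e^{-\tau\J_f}\pi\mathsf S\,\d\tau.$$
Then $\|\mathsf h(\tau)\|_{L^2(e^{-f})}\leq Ce^{-p\tau/2}$. Local estimates give $|h|\leq C_K\rho^p$ on $\{r^2\leq2K|t|\}$ for every $K$. For large $K$, on $\{r^2\geq2K|t|\}$,
$$(\p_t-\Delta-C\rho^{-2})\big(r^p-K|t|r^{p-2}\big)\geq(K-C)r^{p-2}\geq r^{p-2}.$$
The solution is bounded on compact time intervals, so the maximum principle gives $|h|\leq C\rho^p$ everywhere. Schauder estimates give the H\"older bound. At the original scale, the initial data are supported in $\{r\leq C\sqrt\delta\}$.

A general $S$ is the sum of such terms and a term supported outside $\{r\leq\frac14\}$. For the latter we solve outside $\{r\leq\frac1{16}\}$ with zero initial and boundary data; there the geometry is uniformly smooth. We cut the inner solutions off on $\frac12\leq r\leq1$ and the outer one on $\frac18\leq r\leq\frac14$. In these regions the solutions vanish initially and are bounded in $C^{2,\alpha}$. The commutators are of first order, so their norms tend to $0$ with $\delta$. A Neumann series finishes the proof.
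\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $g=\tilde g+h$ consider the Ricci--DeTurck flow
$$\p_tg=-2\Ric(g)+L_{\beta_{\tilde g}h}\,g.$$
This is $(\p_t-\Delta_L)h=\mathcal E+Q(h)$. The error $\mathcal E$ has norm $O(\delta^{1/2})$, and $Q$ is quadratic in our norms because $\rho$ is bounded. By Lemma \ref{parab}, for small $\delta$ there is a solution on $M\times[-\delta,0)$ of norm $O(\delta^{1/2})$. It is smooth for $t>-\delta$, and we shorten the time interval slightly. On $Z_{\rm reg}$ it extends smoothly to $t=0$, with value $g_Z=g_*+h_0$, where $|h_0|_{2,\alpha}\leq C\delta^{1/2}r^p$ near the vertices. From now on $Z$ carries the metric $g_Z$.

On $M_i$, let $h^\sharp$ be $h_0$, cut off where $r\sim R\sqrt t$ for a fixed large $R$. Its norm is $O(\delta^{1/2})$. We apply Lemma \ref{parab} and the contraction mapping principle to $h-h^\sharp$. This gives a solution on $M_i\times(0,\delta]$ which on $Z_{\rm reg}$ is smooth up to $t=0$, with value $g_Z$.

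All these solutions satisfy $|\Rm|\leq C\rho^{-2}\leq C/|t|$. The one on $M$ is singular at $t=0$, because the shrinker is not flat and $|h|_{2,\alpha}=O(\rho^p)$. Near each vertex the set $\{\rho\leq s\}$ has diameter $O(s)$, so they all converge to $Z$ in the Gromov--Hausdorff sense.

Finally, integrating the DeTurck vector field turns them into Ricci flows. This field is smooth on $Z_{\rm reg}$ up to $t=0$. So its integral curves through $Z_{\rm reg}\times\{0\}$ define the embeddings $e$ under which the Ricci flows converge locally smoothly to $g_Z$.
\end{proof}

\end{document}
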